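# The ergodic actions of the infinite-dimensional classical groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be the full orthogonal, unitary or symplectic group of a separable Hilbert space, or a finite product of such groups. We classify all ergodic nonsingular actions of $G$. Each is the quotient of a Gaussian action by a compact group, and both the Gaussian action and the compact group are uniquely determined. We also determine all factor maps and all unitary cocycles. This gives complete invariants for ergodic measures on infinite tensors of any order. It also gives all irreducible admissible representations of the corresponding motion groups, including the ten Cartan motion groups of infinite rank.

## 1. Introduction

### Setting

Fix $\mathbb F_1,\dots,\mathbb F_r\in\{\mathbb R,\mathbb C,\mathbb H\}$. Put $H_i=\ell^2(\mathbb N,\mathbb F_i)$ and
$$G=U(H_1)\times\dots\times U(H_r),$$
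with the strong operator topology. Regard $W=\bigoplus H_i$ as a real Hilbert space. Let $W(n)$ be the span of the first $n$ coordinates of every $H_i$, and let $W_0=\bigcup W(n)$. Let $G(n)\subset G$ be the compact group fixing $W(n)^\perp$ pointwise, and let $G_\infty=\bigcup G(n)$. Let $G^n\subset G_\infty$ be the subgroup fixing $W(n)$ pointwise.

Hilbert spaces are separable, and real unless stated otherwise. Representations of $G$ are strongly continuous and orthogonal or unitary. Measure spaces are standard.

A *nonsingular action* of $G$ is an action by nonsingular transformations mod 0 whose Koopman representation is continuous. (Actions must be taken mod 0; see [GTW].) A *system* is such an action preserving a probability measure. Factors are invariant sub-$\sigma$-algebras, and ergodicity is understood mod 0.

An *array of order $d\ge0$* is a $G_\infty$-equivariant real multilinear map defined on $W_0^d$. A *tensor module* is a real $G_\infty$-module $V$ spanned by the values of countably many arrays. Its algebraic dual $V^*$ carries the topology of pointwise convergence. For example, $V^*$ can be:

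- the infinite Hermitian matrices under $U(\infty)$;
- all infinite complex matrices under $U(\infty)\times U(\infty)$, or any other of the ten classical series of matrix spaces;
- any countable product of spaces of infinite tensors.

Every invariant probability measure on $V^*$ is a system (Lemma 2).

Let $E$ be a representation of $G$ without nonzero invariant vectors. The *Gaussian system* $\Gamma(E)$ is the probability space generated by a copy of $E$ consisting of centred Gaussian variables. Let $\mathcal O(E)$ be the group of orthogonal operators on $E$ commuting with $G$, with the strong topology. It acts on $\Gamma(E)$. For a compact subgroup $K\subset\mathcal O(E)$, let $\Gamma(E)/K$ be the factor of $K$-invariant sets.

### Previous results

*Measures on matrices.* Pickrell [P] classified the ergodic probability measures on the classical matrix spaces, and Olshanski and Vershik [OV] gave another proof for Hermitian matrices. Bufetov [B1] proved that ergodic invariant measures with locally finite corner distributions are finite, on Hermitian and on complex matrices. This led to the ergodic decomposition of the infinite Pickrell and Hua–Pickrell measures [B2, Q].

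*Measures on tensors.* Following Aldous [Al], Kallenberg represented rotation invariant arrays of higher order by multiple Wiener–Itô integrals [Ka2], and gave a unitary version [Ka3]. He solved the uniqueness problem for two-index arrays in [Ka1].

*General actions.* For the infinite symmetric group and related permutation groups, Nessonov and Tsankov reduced nonsingular actions to probability preserving ones (see [T]). These results do not classify the latter.

*Cocycles and representations.* Olshanski classified the admissible representations of the motion groups of finite rank [O1]. In infinite rank, Pickrell [P] reduced the problem to measure classes and cocycles. He showed that the measure classes contain invariant probability measures, and he constructed "induced" cocycles. Shimomura [S] showed that circle-valued cocycles over rotation invariant measures on vectors are coboundaries.

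### New results

**Theorem A (all ergodic actions).**

1. Every ergodic nonsingular action of $G$ is isomorphic to $\Gamma(E)/K$, where $E$ has no nonzero invariant vectors and $K\subset\mathcal O(E)$ is compact. All these actions are ergodic.
2. The factor maps $\Gamma(E)/K\to\Gamma(E')/K'$ are exactly those induced by isometric intertwiners $T:E'\to E$ with $KT\subset TK'$. Two such intertwiners $T_1,T_2$ induce the same map if and only if $T_1\in T_2K'$.
3. The two actions are isomorphic if and only if some orthogonal intertwiner $T$ of $E'$ onto $E$ satisfies $K=TK'T^{-1}$.

Every compact metrizable group $K$ occurs: take $E=W\otimes F$, where $F$ is a faithful representation of $K$.

A *presentation* of a tensor module $V$ is a pair $(E,\Phi)$, with $E$ as above and $\Phi:V\to L^2(\Gamma(E))$ a linear $G_\infty$-equivariant map such that each $\Phi(v)$ has a finite Wiener chaos expansion. It is *minimal* if $\Phi$ is not measurable with respect to a proper closed subspace of $E$. The law of $\Phi$ is a measure on $V^*$. Two presentations are *isomorphic* if an orthogonal intertwiner carries one to the other.

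**Theorem B (ergodic measures on tensors).** Taking laws is a bijection from isomorphism classes of minimal presentations onto ergodic $G_\infty$-invariant probability measures on $V^*$. If $(E_\nu,\Phi_\nu)$ corresponds to $\nu$, then the stabilizer $K_\nu\subset\mathcal O(E_\nu)$ of $\Phi_\nu$ is compact, and $(V^*,\nu)\cong\Gamma(E_\nu)/K_\nu$.

A *bundle* over a system $X$ is a real or complex Hilbert space $M$ with a normal unital $*$-action of $L^\infty(X)$ and a representation of $G$, such that $g(fm)=(gf)(gm)$. Morphisms are bounded maps commuting with both actions. Over an ergodic system, isomorphism classes of complex bundles are the cohomology classes of unitary cocycles.

**Theorem C (all cocycles).** The functor
$$R\longmapsto\big(L^2(\Gamma(E))\otimes R\big)^K$$
is an equivalence from representations of $G\times K$ to bundles over $\Gamma(E)/K$. In particular, every unitary cocycle over $\Gamma(E)$, of finite or infinite dimension, is cohomologous to a representation of $G$.

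Following Olshanski, call a unitary representation of $G_\infty\ltimes V$ *admissible* if it is continuous on each $G(n)$ and on each line in $V$, and the vectors fixed by some $G^n$ are dense.

**Theorem D (the dual of a motion group).** Let $V$ be a tensor module. The irreducible admissible representations of $G_\infty\ltimes V$ are, without repetition,
$$\big(L^2(\Gamma(E_\nu))\otimes\alpha\otimes\beta\big)^{K_\nu}.$$
Here $\nu$ is an ergodic invariant probability measure on $V^*$, and $\alpha$, $\beta$ are irreducible unitary representations of $G$, $K_\nu$ respectively. A vector $v\in V$ acts by multiplication by $e^{i\Phi_\nu(v)}$. Every admissible factor representation is of type I.

To my knowledge, Theorems A, C and D are new, as are the uniqueness and compactness assertions of Theorem B for general tensors. Two intermediate steps have precedents. Proposition 4 is an abstract form of the finiteness results of [P, B1]. Proposition 8 follows in substance from Kallenberg's theorems in the cases they cover. We give short independent proofs of both.

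Theorem D is the counterpart for motion groups of Olshanski's completeness conjecture for reductive $(G,K)$-pairs [O2]. We do not treat the reductive pairs; see Nessonov [Ns] for the complex ones.

The proof uses Vershik's ergodic method [V], Austin's sated extensions [Au], and Veech's method of recovering a factor from self-joinings [Ve]. Lemańczyk, Parreau and Thouvenot applied the last of these to Gaussian automorphisms [LPT].

## 2. Preliminaries

We use the following classical facts.

**(KO)** (Kirillov [Ki], Olshanski [O1]; see [Nb, §3].) A representation of $G_\infty$, continuous on each $G(n)$, extends to $G$ if and only if the vectors fixed by some $G^n$ are dense. Every unitary representation of $G$ is a direct sum of irreducible ones, each contained in a tensor power of $W\otimes\mathbb C$. For $r>1$ this follows by treating one factor at a time. Taking real and imaginary parts, we see that every real representation $R$ is the closed span of the ranges of bounded intertwiners $W^{\otimes d}\to R$, $d\ge0$.

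**(FFT)** (Weyl [W].) Every $G(n)$-invariant real multilinear form on $W(n)$ is a sum of products of invariant bilinear forms, with the arguments grouped in pairs. The invariant bilinear forms are $\sum_i\operatorname{Re}(\langle u_i,v_i\rangle a_i)$, with $a_i\in\mathbb F_i$.

**(Gauss)** (See [J, Chapters 2–5].) We have $L^2(\Gamma(E))=\bigoplus_n\operatorname{Sym}^nE$, and the $n$-th chaos is the closed span of the Wick powers $:\!h^n\!:$, $h\in E$. A contraction $T$ induces the contraction $\Gamma(T)=\bigoplus T^{\otimes n}$. If $E'$ and $E$ are jointly Gaussian and $T:E'\to E$ is the orthogonal projection, then $\Gamma(T)$ is the conditional expectation. A polynomial $Y$ of degree at most $d$ in Gaussian variables satisfies $\|Y\|_p\le(p-1)^{d/2}\|Y\|_2$ for $p\ge2$.

A *block operator* on $W$ is a direct sum of $\mathbb F_i$-linear operators. Let $\mathcal C$ be the semigroup of block contractions. Dilating finite corners to unitaries shows that $G_\infty$ is weakly dense in $\mathcal C$.

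For $I\subset\mathbb N$, let $Q_I$ be the projection onto the coordinates in $I$, and put $Q_n=Q_{\{1,\dots,n\}}$. Given $n$, let $r_\theta\in G(2n)$ rotate each coordinate pair $(j,n+j)$, $j\le n$, by the angle $\theta$. Then
$$Q_nr_\theta Q_n=\cos\theta\cdot Q_n.\tag{1}$$

**Lemma 1.** Let $\rho$ be a representation of $G$ on $R$. Let $R_d$ be the closed span of the ranges of all bounded intertwiners $T:W^{\otimes d}\to R$.

1. The representation $\rho$ extends to a weakly continuous $*$-representation of $\mathcal C$, with $\rho(A)T=TA^{\otimes d}$. Moreover $R=\bigoplus R_d$, and $\rho(t\cdot1)=t^d$ on $R_d$.
2. If $I$ has infinite complement, then $\rho(Q_I)$ is the projection onto the vectors fixed by $\{g\in G_\infty:gQ_I=Q_I\}$.
3. An $R$-valued array of order $d$ takes values in $R_0\oplus\dots\oplus R_d$.

*Proof.* (1) If $g_j\to A$ weakly, then $g_j^{\otimes d}\to A^{\otimes d}$ weakly. By (KO), $\rho(g_j)$ therefore converges weakly to a contraction satisfying the stated formula. The remaining assertions follow from that formula. The $R_d$ are orthogonal because they lie in different eigenspaces of the self-adjoint operator $\rho(1/2)$.

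(2) The projection $Q_I$ is a weak limit of elements of this subgroup, and $\rho(g)\rho(Q_I)=\rho(Q_I)$ for each such element.

(3) Let $\Phi$ be the array and let $u\in W(n)^d$. By part 2, $\rho(Q_n)\Phi(u)=\Phi(u)$. By (1),
$$\rho(\cos\theta)\Phi(u)=\rho(Q_n)\Phi(r_\theta u).$$
The right side is a trigonometric polynomial of degree at most $d$. The $R_j$-component of the left side is $\cos^j\theta$ times that of $\Phi(u)$. So the latter vanishes for $j>d$. ∎

We call $R_d$ the part of *degree* $d$. Intertwiners and closed invariant subspaces respect this grading. The space $R_0$ consists of the invariant vectors, and $\rho(0)$ is the projection onto it.

In a system, $\rho$ denotes the Koopman representation. For $I$ with infinite complement, $\rho(Q_I)$ is the conditional expectation onto a $\sigma$-algebra $\mathcal F_I$. If $I$ and $I'$ are disjoint, then $\rho(Q_I)\rho(Q_{I'})=\rho(0)$. Hence
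$$\mathcal F_I\text{ and }\mathcal F_{I'}\text{ are independent if the system is ergodic.}\tag{2}$$
If $J$ is a block isometry, then $\rho(J)$ is an isometry. It is thus a strong limit of operators $\rho(g)$, and so it is induced by an embedding of the measure algebra into itself.

**Lemma 2.** Every invariant probability measure $\nu$ on $V^*$ is a system. Every system has such a model, in which any prescribed countable family of $L^2$-valued arrays appears among the coordinates. The measure $\nu$ has a unique decomposition into ergodic invariant probability measures. If some of the coordinate arrays generate an ergodic factor $X$, then almost every ergodic component is an extension of $X$.

*Proof.* Each cylinder function is fixed by some $G^n$, so (KO) extends the Koopman representation to $G$. The new operators are strong limits of the old ones, hence come from automorphisms of the measure algebra.

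Conversely, given a system, enlarge the prescribed family to a countable family of arrays $\Phi_a$, of orders $d_a$, whose values span a dense subspace of $L^2$. Their joint law on the dual of $V=\bigoplus W_0^{\otimes d_a}$ is the required model.

Apply the ergodic decomposition theorem to a countable subgroup of $G_\infty$ meeting each $G(n)$ densely. By continuity, it has the same invariant and ergodic measures as $G_\infty$.

Finally, if $X$ is an ergodic factor, then $\rho(0)f$ is constant for $f\in L^2(X)$. So $X$ is independent of the invariant $\sigma$-algebra, and its coordinates have the same law in almost every component. ∎

Let $E_0=0$. On $L^2(\Gamma(E))$ the operator $\rho(t)$ is the second quantization of its restriction to $E$. So the $n$-th chaos contains only degrees $\ge n$. Thus $\Gamma(E)$ is ergodic, and
$$L^2(\Gamma(E))_d\subset\bigoplus_{n\le d}\operatorname{Sym}^nE.\tag{3}$$

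**Lemma 3.**

1. The values of an array with values in $L^\infty(\Gamma(E))$ are constant functions.
2. A closed invariant subspace of $L^2(\Gamma(E))$ consisting of centred Gaussian variables lies in $E$.

*Proof.* By Lemma 1 and (3), it suffices to consider a function $f=\sum f_n$ with a finite chaos expansion. For $h\in E$, let $L_t=\exp(th-t^2\|h\|^2/2)$. Then
$$p(t)=\mathbb E[fL_t]=\sum_n\frac{t^n}{n!}\,\mathbb E[f_n:\!h^n\!:]$$
is a polynomial. If $f$ is bounded, so is $p$, for every $h$. Hence $f$ is constant.

If $f$ is centred Gaussian with variance $s^2$, Jensen's inequality for the probability density $L_t$ gives
$$a\,p(t)-\tfrac12t^2\|h\|^2=\mathbb E\big[L_t\log(e^{af}/L_t)\big]\le\log\mathbb Ee^{af}=\tfrac12a^2s^2.$$
Taking $a=\pm t$ gives $|p(t)|\le C|t|$. Hence $f=f_1\in E$. ∎

## 3. Finiteness

**Proposition 4.** Let $G_\infty$ act nonsingularly on $(X,\mu)$, with Koopman representation continuous on each $G(n)$. Suppose that $\mu\neq 0$ is equivalent to a countable sum of finite measures, each invariant under some $G^n$. Then $\mu$ is equivalent to an invariant probability measure.

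*Proof.* The Koopman representation $\rho$ commutes with $f\mapsto|f|$. A function $f\ge0$ is fixed by $g$ exactly when the measure $f^2\mu$ is. Summing countably many nonnegative invariant vectors gives one with maximal support $X_0$. We must show that $X\setminus X_0$ is null.

Suppose it is not. Let $R\subset L^2(X\setminus X_0)$ be the closure of the space of vectors fixed by some $G^n$. By hypothesis $R\neq0$. By (KO) it is a representation of $G$, and $R_0=0$. Let $k\ge1$ be its lowest degree.

The operators $\rho(A)$, $A\in\mathcal C$, preserve positivity on $R$, being weak limits of operators that do. So does the projection onto $R_k$, which is $P=\lim_{t\downarrow0}t^{-k}\rho(t)$. The nonnegative vectors fixed by some $G^n$ span a dense subspace of $R$. Applying $P$ to one of them gives a nonzero $h\ge0$ in $R_k$ that is fixed by some $G^n$.

By (1),
$$\langle\rho(r_{\theta+\pi/2})h,\rho(r_\theta)h\rangle=\langle\rho(0)h,h\rangle=0.$$
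So these two nonnegative functions have product zero.

Since $h\in R_k$, the map $\theta\mapsto\rho(r_\theta)h$ is a trigonometric polynomial of degree at most $k$ with coefficients in $L^2$. Evaluating the coefficients at $x$ gives a scalar trigonometric polynomial $p_x$. For almost every $x$ we have $p_x(\theta)p_x(\theta+\pi/2)=0$ for all rational $\theta$, which forces $p_x=0$. Thus $h=0$, a contradiction. ∎

By (KO), the hypothesis holds for every nonsingular action of $G$. If the action is ergodic, the equivalent invariant probability measure is unique. So Theorem A reduces to a statement about ergodic systems.

The hypothesis also holds for any locally finite invariant measure on $V^*$, since countably many cylinder sets of finite measure cover $V^*$. If that measure is ergodic, its density with respect to the invariant probability measure is constant. It is therefore finite. This is the theorem of [B1] for every tensor module.

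**Lemma 5.** Let $X$ be an ergodic system and let $\Phi$ be an array with values in the real measurable functions on $X$. Then every $\Phi(u)$ has finite moments of all orders.

*Proof.* Choose a version $\Phi_x$ that is multilinear for every $x$, and fix $u\in W(m)^d$. Let $A,A':W(m)\to W(N)$ be independent random block operators. Their entries are independent standard $\mathbb F_i$-Gaussians, scaled to have mean square $1/N$. For a bounded continuous $\psi:\mathbb R\to\mathbb R$, put
$$Z_N(x)=\mathbb E_A\,\psi(\Phi_x(Au)).$$

For $N\ge2m$, write $B=(A,A'):W(2m)\to W(N)$ as $gS$, with $g\in G(N)$ and $S=(B^*B)^{1/2}$. By the law of large numbers, $S\to1$ in probability. Let $u'$ be $u$ shifted to the coordinates $m+1,\dots,2m$. Invariance gives
$$\mathbb EZ_N=\mathbb E_S\mathbb E\,\psi(\Phi(Su))\longrightarrow\mathbb E\,\psi(\Phi(u)),$$
$$\mathbb EZ_N^2=\mathbb E_S\mathbb E\big[\psi(\Phi(Su))\,\psi(\Phi(Su'))\big]\longrightarrow\big(\mathbb E\,\psi(\Phi(u))\big)^2.$$
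The second limit uses (2). So $Z_N$ converges in $L^2$ to the constant $\mathbb E\,\psi(\Phi(u))$.

Apply this to a countable convergence-determining family of functions $\psi$, and pass to a subsequence. We obtain a point $x$ for which $Y_N=\Phi_x(Au)$ converges in law to $\Phi(u)$.

Each $Y_N$ is a polynomial of degree at most $d$ in Gaussian variables. By (Gauss) and the Paley–Zygmund inequality, $\mathbb P(|Y_N|\ge\frac12\|Y_N\|_2)\ge c_d>0$. Tightness therefore bounds $\|Y_N\|_2$, and (Gauss) then bounds every $\|Y_N\|_p$. These bounds pass to the limit. ∎

## 4. Every ergodic system is a factor of a Gaussian system

For a system $X$ and $d\ge1$, let $\mathcal D_d(X)$ be the $\sigma$-algebra generated by the spaces $L^2(X)_j$ with $j<d$. If $Y$ extends $X$, then $\mathcal D_d(X)\subset\mathcal D_d(Y)$. Call an ergodic system $X$ *sated* if
$$\mathbb E[f\mid\mathcal D_d(Y)]=\mathbb E[f\mid\mathcal D_d(X)]$$
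for every ergodic extension $Y$, every $d$ and every $f\in L^2(X)$.

**Lemma 6.** Every ergodic system has a sated extension.

*Proof.* We build a tower of ergodic extensions $X=X^1,X^2,\dots$ and choose a countable dense subset of each $L^2(X^k)$. At stage $n$ we treat one pair $(f,d)$, with $f$ in a subset already chosen. We arrange that every pair is treated infinitely often.

At that stage, choose $X^{n+1}$ so that $\|\mathbb E[f\mid\mathcal D_d(X^{n+1})]\|^2$ is within $1/n$ of its supremum over all ergodic extensions of $X^n$.

The inverse limit $X^\infty$ is an ergodic system, because $\bigcup L^2(X^n)$ is dense in its $L^2$. Let $Y$ be an ergodic extension of $X^\infty$. If $(f,d)$ is treated at stage $n$, then
$$\|\mathbb E[f\mid\mathcal D_d(Y)]\|^2\le\|\mathbb E[f\mid\mathcal D_d(X^\infty)]\|^2+1/n.$$
Let $n\to\infty$. Since the two $\sigma$-algebras are nested, the two projections of $f$ agree. Such functions $f$ are dense. ∎

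Define the *primitive* space of degree $d$ by
$$E_d=\{f\in L^2(X)_d:\ \mathbb E[f\mid\mathcal D_d(X)]=0\}.$$

**Lemma 7.** Let $X$ be sated and let $f\in E_d$. Let $Y$ be any extension of $X$, ergodic or not. If $Z_1,\dots,Z_k$ are values of $L^2(Y)$-valued arrays of orders less than $d$, then $\mathbb E[f\mid Z_1,\dots,Z_k]=0$.

*Proof.* Take a model of $Y$ whose coordinates include these arrays and arrays generating $X$. Almost every ergodic component $Y_z$ extends $X$, and the arrays are square integrable on it. By Lemma 1(3), each $Z_i$ is $\mathcal D_d(Y_z)$-measurable. So $f\,\psi(Z_1,\dots,Z_k)$ has integral zero on $Y_z$ for every bounded Borel $\psi$. Now integrate over $z$. ∎

**Proposition 8.** Every sated system is Gaussian. Hence every ergodic system is a factor of some $\Gamma(E)$.

*Proof.* Let $X$ be sated and put $E=\bigoplus_{d\ge1}E_d$. Conditional expectation onto $\mathcal D_d(X)$ commutes with $G$. So $L^2(X)_d$ is the sum of $E_d$ and a space of $\mathcal D_d(X)$-measurable functions. By induction on $d$, the space $E$ generates the whole $\sigma$-algebra. It remains to show that $E$ is a Gaussian space.

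For $v=1,\dots,k$, take a bounded intertwiner $T_v:W^{\otimes d_v}\to E_{d_v}$ and a tuple $u_v\in W_0^{d_v}$. Variables of the form $T_v(u_v)$ span a dense subspace of $E$. By Lemma 5,
$$\Lambda(u)=\mathbb E\prod_vT_v(u_v)$$
is a well-defined invariant multilinear form. We show that it obeys Wick's formula.

*Step 1: expansion over graphs.* Let $S$ be the set of all $\sum d_v$ argument slots, and write $u=(u_s)_{s\in S}$. Let $P$ be a perfect matching of $S$. Choose disjoint infinite sets $I_e\subset\mathbb N$, for $e\in P$, whose union has infinite complement. Let $J_e$ be the block isometry induced by a bijection $\mathbb N\to I_e$. Put $u^P_s=J_eu_s$ for $s\in e$. Then
$$\Lambda(u)=\sum_P\Lambda(u^P).\tag{4}$$

Indeed, all the vectors involved lie in one $W(n)$. By (FFT), it suffices to check (4) for a product of invariant bilinear forms along a matching $P'$. Such a product takes the same value at $u^{P'}$ as at $u$. It vanishes at $u^P$ for $P\ne P'$, since different $J_e$ have disjointly supported ranges.

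View $P$ as a multigraph on the vertices $1,\dots,k$, in which $v$ has degree $d_v$. Put $Y_v=T_v(u_v^P)$, so that $\Lambda(u^P)=\mathbb E\prod Y_v$.

*Step 2: graphs with a loop contribute zero.* Let $e$ be a loop at $v$, and let $I=\bigcup_{e'\ne e}I_{e'}$. Every $Y_w$ with $w\ne v$ is $\mathcal F_I$-measurable. By Lemma 1,
$$\mathbb E[Y_v\mid\mathcal F_I]=T_v(Q_Iu^P_v)=0.$$

*Step 3: graphs with a component of at least three vertices contribute zero.* We may assume that $P$ has no loops. In such a component choose a vertex $v$ of maximal degree $d$. Every other vertex $w$ has fewer than $d$ edges to $v$, since otherwise $\{v,w\}$ would be the whole component.

Let $J$ be the block isometry induced by a bijection $\mathbb N\to\bigcup_{e\text{ at }v}I_e$. Put
$$\iota(g)=JgJ^*+1-JJ^*.$$
Let $X'$ be the space $X$ with the action $g\mapsto\rho(\iota(g))$. Since $\iota(g)J=Jg$, the embedding $\rho(J)$ makes $X'$ an extension of $X$.

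Under this embedding, $Y_v$ is the image of $T_v(J^*u_v^P)\in E_d$. Now let $w\neq v$ have $j<d$ edges to $v$. Then $j$ arguments of $Y_w$ lie in $JW_0$, and its remaining arguments $b$ are fixed by $\iota(G)$. So, up to the order of the slots, $Y_w$ is a value of
$$(a_1,\dots,a_j)\longmapsto T_w(Ja_1,\dots,Ja_j,b).$$
This is an array of order $j<d$ on $X'$. Lemma 7 gives $\mathbb E[Y_v\mid Y_w,\ w\ne v]=0$. Hence $\Lambda(u^P)=0$.

*Step 4: Wick's formula.* In every remaining graph, each component has exactly two vertices. By (2), $\Lambda(u^P)$ is the product of $\mathbb E[Y_vY_w]$ over the components. By invariance, these factors do not depend on the choice of the $J_e$.

For a fixed pair $\{v,w\}$, the sum of these factors over all matchings between the slots of $v$ and those of $w$ is $\mathbb E[T_v(u_v)T_w(u_w)]$. This is the case $k=2$ of what we have already proved. Therefore
$$\mathbb E\prod_vT_v(u_v)=\sum_{\text{pairings of }\{1,\dots,k\}}\ \prod_{\{v,w\}}\mathbb E[T_v(u_v)T_w(u_w)].$$
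Gaussian laws are determined by their moments, so the variables $T_v(u_v)$ are jointly centred Gaussian. Their closed span $E$ is thus a Gaussian space, and $X=\Gamma(E)$. The last assertion follows from Lemma 6. ∎

## 5. Proofs of Theorems A and B

Call a factor $\mathcal B$ of $\Gamma(E)$ *full* if it is not contained in the $\sigma$-algebra of a proper closed subspace of $E$.

For $f\in L^2(\Gamma(E))$ and $n\ge1$, regard the chaos component $f_n$ as a Hilbert–Schmidt operator $E^{\otimes(n-1)}\to E$. Since $f_n$ is a symmetric tensor, $f$ is measurable with respect to a closed subspace $F$ exactly when every $f_n$ has range in $F$. The closed span of these ranges, over $f\in L^2(\mathcal B)$, is therefore the smallest $F$ such that $\mathcal B$ lies in $\Gamma(F)$. This subspace is $G$-invariant. By Proposition 8, *every ergodic system is a full factor of a Gaussian system.*

We will use the following property of a full factor $\mathcal B$ and a contraction $T$ defined on $E$:
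$$\text{if }\Gamma(T)\text{ is isometric on }L^2(\mathcal B),\text{ then }T\text{ is an isometry.}\tag{5}$$
Indeed, $\Gamma(T^*T)$ then fixes $L^2(\mathcal B)$ pointwise. Its powers converge strongly to the conditional expectation onto $\Gamma(\ker(1-T^*T))$. By fullness, that kernel is $E$.

**Lemma 9.** Let $\mathcal B$ be a full factor of $\Gamma(E')$, and let $\vartheta$ be an equivariant measure preserving embedding of $\mathcal B$ into $\Gamma(E)$. Let $\lambda$ be the relatively independent joining of $\Gamma(E')$ and $\Gamma(E)$ over $\mathcal B$. Then almost every ergodic component of $\lambda$ is the graph joining of an isometric intertwiner $T:E'\to E$ with $\Gamma(T)=\vartheta$ on $L^2(\mathcal B)$.

*Proof.* By Lemma 2, almost every component is an ergodic joining of the two systems. In it, $f=\vartheta f$ for a countable dense set of $f\in L^2(\mathcal B)$, and hence for all such $f$.

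By Proposition 8, this component is a factor of some $\Gamma(F)$. By Lemma 3(2), both $E'$ and $E$ lie in $F$. They are therefore jointly Gaussian. Let $T:E'\to E$ be the orthogonal projection, which is an intertwiner. By (Gauss), $\Gamma(T)f=\vartheta f$ for $f\in L^2(\mathcal B)$. By (5), $T$ is an isometry. So the joining identifies every $f\in L^2(\Gamma(E'))$ with $\Gamma(T)f$. ∎

For a factor $\mathcal B$, let $K_{\mathcal B}\subset\mathcal O(E)$ be the group of all $k$ such that $\Gamma(k)$ fixes $L^2(\mathcal B)$ pointwise. For a compact group $K\subset\mathcal O(E)$, let $\mathcal B_K$ be the factor of $K$-invariant sets.

**Proposition 10.** The maps $\mathcal B\mapsto K_{\mathcal B}$ and $K\mapsto\mathcal B_K$ are mutually inverse bijections between the full factors of $\Gamma(E)$ and the compact subgroups of $\mathcal O(E)$.

*Proof.* Let $\mathcal B$ be full. The group $K_{\mathcal B}$ commutes with the compact operators $f_nf_n^*$, for $f\in L^2(\mathcal B)$. Their eigenspaces for nonzero eigenvalues are finite-dimensional and span a dense subspace of $E$. So $E$ is an orthogonal sum of finite-dimensional $K_{\mathcal B}$-invariant subspaces. Thus $K_{\mathcal B}$ is a closed subgroup of a product of compact orthogonal groups, and is compact.

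Apply Lemma 9 with $E'=E$ and $\vartheta$ the inclusion. For each resulting $T$, the contraction $\Gamma(T)$ fixes $L^2(\mathcal B)$ pointwise, and hence so does its adjoint $\Gamma(T^*)$. By (5), $T^*$ is also an isometry. Thus $T\in K_{\mathcal B}$.

If $f$ is $K_{\mathcal B}$-invariant, it follows that $f(x')=f(x)$ in almost every component, and hence $\lambda$-almost everywhere. Then
$$\|\mathbb E[f\mid\mathcal B]\|^2=\int f(x')f(x)\,d\lambda=\|f\|^2,$$
so $f$ is $\mathcal B$-measurable. This proves $\mathcal B=\mathcal B_{K_{\mathcal B}}$.

Conversely, let $K$ be compact. Then $E$ is a sum of finite-dimensional $K$-invariant subspaces $F$. If $(\xi_i)$ is an orthonormal basis of $F$, then $\sum\xi_i^2$ is $K$-invariant, and its second chaos component has range $F$. So $\mathcal B_K$ is full.

Let $k\in K_{\mathcal B_K}$. Then $\int_K\Gamma(kl)\,dl=\int_K\Gamma(l)\,dl$. Writing $\lambda_l$ for the graph self-joining of $l$, this says
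$$\int_K\lambda_{kl}\,dl=\int_K\lambda_l\,dl.$$
Graph joinings are ergodic, and $l\mapsto\lambda_l$ is continuous and injective. By uniqueness of the ergodic decomposition, the Haar measure of $K$ equals its translate by $k$. Hence $k\in K$. ∎

**Proof of Theorem A.** Part 1 follows from Propositions 4, 8 and 10.

For part 2, a factor map is an equivariant embedding $\vartheta:\mathcal B_{K'}\to\mathcal B_K$. By Lemma 9, it is induced by an isometric intertwiner $T$.

Suppose that two isometric intertwiners $T_1,T_2$ induce the same map on $L^2(\mathcal B_{K'})$. Then $\Gamma(T_2^*T_1)$ and its adjoint fix this space pointwise. By (5) and Proposition 10, $k'=T_2^*T_1$ belongs to $K'$. Since $k'$ is isometric, the range of $T_1$ lies in that of $T_2$. Hence $T_1=T_2k'$.

Applying this to $kT$ and $T$, for $k\in K$, gives $KT\subset TK'$. The converse assertions of part 2 are immediate.

For part 3, if $\vartheta$ is onto, then $\mathcal B_K$ lies in $\Gamma(TE')$. By fullness $T$ is onto, and Proposition 10 gives $K=TK'T^{-1}$. The converse is again immediate. ∎

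**Proof of Theorem B.** The law of a presentation is invariant. It is ergodic, being a factor of $\Gamma(E)$.

Conversely, let $\nu$ be ergodic, and realize $(V^*,\nu)$ as a full factor of some $\Gamma(E)$. Let $\Phi(v)$ be the coordinate function $x\mapsto\langle x,v\rangle$. It is square integrable by Lemma 5. It has a finite chaos expansion by Lemma 1(3) and (3). Fullness says precisely that $(E,\Phi)$ is minimal.

Two minimal presentations with the same law give an isomorphism of full factors carrying $\Phi'$ to $\Phi$. By Lemma 9 and fullness, it is induced by an orthogonal intertwiner. The statements about $K_\nu$ follow from Proposition 10. ∎

## 6. Proof of Theorem C

It suffices to treat real bundles. A complex bundle or representation is a real one together with an orthogonal endomorphism of square $-1$, and the functor preserves adjoints.

For $m,m'$ in a bundle over $X$, let $(m|m')\in L^1(X)$ be the fibrewise inner product. It is defined by $\mathbb E[f\,(m|m')]=\langle fm,m'\rangle$. In Steps 1–3, $X=\Gamma(E)$.

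*Step 1: equivariant operator fields are constant.* Let $R,R'$ be representations of $G$. Let $w\mapsto B_w$ be an array with values in the bounded $L^\infty(X)$-linear operators $L^2(X)\otimes R\to L^2(X)\otimes R'$, where $G$ acts on operators by conjugation. We claim that $B_w=1\otimes b_w$ for some operators $b_w$.

Take bounded intertwiners $T:W^{\otimes p}\to R$ and $T':W^{\otimes q}\to R'$. Then
$$(w,a,a')\longmapsto\big(B_w(1\otimes T(a))\,\big|\,1\otimes T'(a')\big)$$
is an $L^\infty(X)$-valued array. Its values are constants by Lemma 3(1). The claim follows by (KO).

In particular, taking arrays of order $0$, every morphism between such product bundles has the form $1\otimes b$.

*Step 2: for any bundle $M$, the bundle $N=M\otimes W$ embeds in a product bundle.* Embed $N$ as an $L^\infty(X)$-module in $L^2(X;\ell^2)$. Adjoin to $X$ independent standard Gaussians $y_i$, and put $\zeta(n)=\sum_in_iy_i$. Let $Y$ be the probability space generated by $X$ and the variables $\zeta(n)$. For $f\in L^\infty(X)$,
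$$\mathbb E[fe^{i\zeta(n)}]=\mathbb E[fe^{-(n|n)/2}].\tag{6}$$
These expectations determine the joint law, and they are $G$-invariant. So the rule $g\zeta(n)=\zeta(gn)$ makes $Y$ a system extending $X$. The map $\zeta:N\to L^2(Y)$ is an isometric $L^\infty(X)$-linear intertwiner.

The factor $W$ ensures that $Y$ is ergodic. To see this, let $g_j\to0$ weakly. Then $(n|g_jn')\to0$ in $L^1$ for all $n,n'$, because
$$\big(m\otimes w\,\big|\,g_j(m'\otimes w')\big)=\langle w,g_jw'\rangle\,(m|g_jm').$$
Take $F=fe^{i\zeta(n)}$ and $h=fe^{-(n|n)/2}$, and define $F'$, $h'$ likewise from $f'$, $n'$. By (6) and the ergodicity of $X$,
$$\mathbb E[F\cdot g_jF']=\mathbb E[h\cdot g_jh']+o(1)\longrightarrow\mathbb Eh\,\mathbb Eh'=\mathbb EF\,\mathbb EF'.$$
Such functions $F$ span a dense subspace of the complex $L^2(Y)$. So $Y$ is ergodic.

By Proposition 8, $Y$ is a factor of some $\Gamma(\widetilde E)$. By Lemma 3(2), $E\subset\widetilde E$. Hence $\zeta$ embeds $N$ in
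$$L^2(\Gamma(\widetilde E))=L^2(X)\otimes R,\qquad R=L^2(\Gamma(\widetilde E\ominus E)).$$

*Step 3: $M$ is a product bundle.* For $v,w\in W_0$, let $e_{vw}$ be the operator $\langle\cdot,w\rangle v$ on $W$. By Step 1,
$$\zeta\,(1\otimes e_{vw})\,\zeta^*=1\otimes b_{vw}.$$
Define the closed $G$-invariant subspace
$$M^\flat=\{m\in M:\ \zeta(m\otimes v)\in1\otimes R\text{ for all }v\in W\}.$$

Fix a unit vector $w\in W_0$. The map $m\mapsto\zeta(m\otimes w)$ is an isometric module isomorphism of $M$ onto $L^2(X)\otimes b_{ww}R$. If $\zeta(m\otimes w)=1\otimes a$, then $\zeta(m\otimes v)=1\otimes b_{vw}a$ for every $v\in W_0$. So this isomorphism carries $M^\flat$ onto $1\otimes b_{ww}R$. Consequently $f\otimes m\mapsto fm$ is an isomorphism of bundles $L^2(X)\otimes M^\flat\to M$.

*Step 4: descent.* Now let $M$ be a bundle over $\Gamma(E)/K$, and write $L=L^2(\Gamma(E))$. Let $\widetilde M$ be the pullback of $M$ to $\Gamma(E)$. It is the closed span of symbols $f\cdot m$, with $f\in L^\infty(\Gamma(E))$ and $m\in M$, under the inner product $\mathbb E[ff'(m|m')]$. The group $G\times K$ acts by $(g,k)(f\cdot m)=(gkf)\cdot(gm)$. Averaging over $K$ shows that $\widetilde M^K=M$.

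By Step 3, $\widetilde M=L\otimes R$. The action of $k\in K$, composed with $\Gamma(k)^{-1}\otimes1$, is a bundle morphism. By Step 1, $k$ therefore acts as $\Gamma(k)\otimes\tau(k)$. Here $\tau$ is a continuous representation of $K$ commuting with $G$. So $M=(L\otimes R)^K$, and the functor is essentially surjective.

It remains to identify the morphisms. First, the complexification of $L$ contains every irreducible representation of $K$. Indeed, each nonzero $K$-isotypic component of $E$ is $G$-invariant. It is infinite-dimensional, since $\rho(g_j)\to0$ weakly on $E$ when $g_j\to0$ weakly. Thus $E\cong E^{\oplus n}$ as a representation of $K$, and $\operatorname{Sym}^nE$ contains $E^{\otimes n}$. The complexified tensor powers of a faithful real representation contain all irreducible representations.

Now let $R$ be any representation of $G\times K$. The closed submodule of $L\otimes R$ generated by $(L\otimes R)^K$ is $G\times K$-invariant. By Step 1, its orthogonal complement has the form $L\otimes R''$. This complement has no nonzero $K$-fixed vector, so $R''=0$ by the previous paragraph. Hence the pullback of $(L\otimes R)^K$ is $L\otimes R$.

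A morphism $(L\otimes R)^K\to(L\otimes R')^K$ therefore extends uniquely to a $K$-equivariant morphism $L\otimes R\to L\otimes R'$. By Step 1 this extension is $1\otimes b$, for a unique $G\times K$-intertwiner $b$. ∎

## 7. Proof of Theorem D

Let $M$ be a nonzero admissible representation. Since $V$ has countable dimension, the spectral theorem gives a projection-valued measure $P$ on $V^*$ such that $v$ acts by $\int e^{i\langle x,v\rangle}dP(x)$. Its measure class is $G_\infty$-invariant. The associated Koopman representation is measurable, hence continuous, on each $G(n)$.

If $m$ is fixed by $G^n$, then $\|P(\cdot)m\|^2$ is a finite $G^n$-invariant measure. Such vectors $m$ are dense. By Proposition 4, the class of $P$ contains an invariant probability measure $\nu$.

By (KO) and Lemma 2, the actions on $M$ and on $(V^*,\nu)$ extend to $G$. By continuity, $M$ is a bundle over $(V^*,\nu)$. The operators from $V$ generate $L^\infty(\nu)$. So the commutant of the representation is the algebra of bundle endomorphisms.

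Invariant subsets of $V^*$ give central projections. Hence, for a factor representation, $\nu$ is ergodic. It is then uniquely determined by the representation. Conversely, every nonzero complex bundle over an ergodic $(V^*,\nu)$ gives an admissible representation with the measure class of $\nu$. For a fixed $\nu$, intertwiners are the same as bundle morphisms.

By Theorems B and C, these bundles correspond to the unitary representations of $G\times K_\nu$, with the same intertwiners. By (KO) and the Peter–Weyl theorem, those are direct sums of the irreducible representations $\alpha\otimes\beta$. This proves both assertions. ∎

**Example: Hermitian matrices.** The ergodic measures of [P, OV] are the laws of
$$\gamma_1\mathbf 1+\sqrt{\gamma_2}\,Z+\sum_jx_j(\xi_j\xi_j^*-\mathbf 1).$$
Here $\gamma_1\in\mathbb R$, $\gamma_2\ge0$, and the $x_j$ are nonzero reals with $\sum x_j^2<\infty$. The GUE matrix $Z$ and the standard complex Gaussian vectors $\xi_j$ are independent.

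This is a minimal presentation, with $Z$ omitted when $\gamma_2=0$. An element of its stabilizer fixes $Z$ and mixes the $\xi_j$ by a unitary commuting with $\operatorname{diag}(x_j)$. Hence
$$K_\nu=\prod_{a\ne0}U(m_a),\qquad m_a=\#\{j:x_j=a\}.$$
So the irreducible admissible representations of the semidirect product of $U(\infty)$ with the finitely supported Hermitian matrices are classified by:

- the parameters $(\gamma_1,\gamma_2,\{x_j\})$;
- a pair of partitions, which labels $\alpha$;
- a highest weight for each $U(m_a)$, all but finitely many of them zero.

## References

[Al] D. Aldous, Representations for partially exchangeable arrays of random variables, *J. Multivariate Anal.* 11 (1981).

[Au] T. Austin, Pleasant extensions retaining algebraic structure, I, *J. Anal. Math.* 125 (2015).

[B1] A. I. Bufetov, Finiteness of ergodic unitarily invariant measures on spaces of infinite matrices, arXiv:1108.2737.

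[B2] A. I. Bufetov, Infinite determinantal measures and the ergodic decomposition of infinite Pickrell measures I, arXiv:1312.3161, and its sequels II and III.

[GTW] E. Glasner, B. Tsirelson, B. Weiss, The automorphism group of the Gaussian measure cannot act pointwise, *Israel J. Math.* 148 (2005).

[J] S. Janson, *Gaussian Hilbert Spaces*, Cambridge University Press, 1997.

[Ka1] O. Kallenberg, Some new representations in bivariate exchangeability, *Probab. Theory Related Fields* 77 (1988).

[Ka2] O. Kallenberg, Random arrays and functionals with multivariate rotational symmetries, *Probab. Theory Related Fields* 103 (1995).

[Ka3] O. Kallenberg, Schoenberg's theorem and unitarily invariant random arrays, *J. Theoret. Probab.* 25 (2012).

[Ki] A. A. Kirillov, Representations of the infinite-dimensional unitary group, *Soviet Math. Dokl.* 14 (1973).

[LPT] M. Lemańczyk, F. Parreau, J.-P. Thouvenot, Gaussian automorphisms whose ergodic self-joinings are Gaussian, *Fund. Math.* 164 (2000).

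[Nb] K.-H. Neeb, Unitary representations of unitary groups, arXiv:1308.1500.

[Ns] N. I. Nessonov, A complete classification of the admissible representations of infinite-dimensional classical matrix groups, arXiv:funct-an/9704002.

[O1] G. I. Olshanski, Unitary representations of the infinite-dimensional classical groups $U(p,\infty)$, $SO_0(p,\infty)$, $Sp(p,\infty)$ and the corresponding motion groups, *Funct. Anal. Appl.* 12 (1978).

[O2] G. I. Olshanski, Unitary representations of infinite-dimensional pairs $(G,K)$ and the formalism of R. Howe, in *Representation of Lie Groups and Related Topics*, Gordon and Breach, 1990.

[OV] G. Olshanski, A. Vershik, Ergodic unitarily invariant measures on the space of infinite Hermitian matrices, arXiv:math/9601215.

[P] D. Pickrell, Mackey analysis of infinite classical motion groups, *Pacific J. Math.* 150 (1991).

[Q] Y. Qiu, Infinite random matrices and ergodic decomposition of finite or infinite Hua–Pickrell measures, arXiv:1410.1167.

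[S] H. Shimomura, 1-cocycles for rotationally invariant measures, *Publ. RIMS* 33 (1997).

[T] T. Tsankov, Non-singular and probability measure-preserving actions of infinite permutation groups, arXiv:2411.04716.

[Ve] W. A. Veech, A criterion for a process to be prime, *Monatsh. Math.* 94 (1982).

[V] A. M. Vershik, Description of invariant measures for the actions of some infinite-dimensional groups, *Dokl. Akad. Nauk SSSR* 218 (1974).

[W] H. Weyl, *The Classical Groups*, Princeton University Press, 1946.
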